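# Return to equilibrium and quantum fluctuation theorems at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a finite quantum system coupled to free thermal Fermi or Bose reservoirs through analytic form factors that are non-degenerate at every real energy. We prove a Ruelle–Perron–Frobenius theorem for its quantum transfer operators, with no small parameter. At every coupling strength and all positive temperatures, an irreducibly coupled system relaxes exponentially to a steady state. Its entropy production satisfies the full Evans–Searles and Gallavotti–Cohen large deviation principles, and the strong principle of regular entropic fluctuations holds on the whole real line. In particular, the Ohmic spin–boson model with Gaussian cutoff returns to equilibrium for all non-zero values of the coupling and the tunnelling amplitude.

## 1. Introduction

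Benoist, Bruneau, Jakšić, Panati and Pillet [1] formulated quantum Evans–Searles and Gallavotti–Cohen fluctuation theorems, together with a strong quantum *principle of regular entropic fluctuations* (PREF). They derived these from axioms on the resonances of quantum transfer operators, in analogy with Ruelle's thermodynamic formalism. Ruelle's theory rests on a Perron–Frobenius theorem that needs no small parameter. The quantum resonances, in contrast, have been controlled only by perturbation theory.

**Previous results.**

- The best fluctuation theorem for the spin–fermion model is [2]; see also the review [3]. For each $\vartheta>0$ there is $\Lambda>0$ such that the PREF holds on $(-\vartheta,1+\vartheta)$ for couplings $0<|\lambda|<\Lambda$. Since $\Lambda$ shrinks as $\vartheta$ grows, this gives only a local large deviation principle. De Roeck [4] treated Bose reservoirs, also at weak coupling.
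- Return to equilibrium [5–8] and convergence to a non-equilibrium steady state [9–11] are known at weak coupling.
- Könenberg, Merkli and Song [12] allow any coupling in the spin–boson model, but need small tunnelling. Møller [13] obtains spectral information at any coupling, but not return to equilibrium.
- Quasi-free models can be solved exactly [14], and steady states are known for their weakly interacting perturbations [15].

**What is new.** Theorem 1 removes the small parameter. It proves relaxation, the full large deviation principles, the strong PREF on $\mathbb R$, and strict positivity of entropy production at every coupling, for both statistics. The golden rule condition is replaced by non-degeneracy of the form factors at all real energies. Section 9 shows that the golden rule condition alone does not give relaxation at all couplings. Without non-degeneracy, Theorem 2 extends relaxation from weak coupling to all couplings outside a discrete set.

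**Method.** We work in the complex-translated Fock space of Jakšić and Pillet [5, 9]. There are three steps.

1. A pull-through estimate, of the kind used for ground states in constructive field theory, shows that the transfer semigroup is quasi-compact at every coupling (Section 4).
2. Leading right eigenvectors depend on the future of the fields, and leading left eigenvectors on their past. A Phragmén–Lindelöf argument separates the two dependences, and this forces positive eigenvectors to have non-zero pairing (Section 5).
3. The Krein–Rutman argument then gives a simple dominant eigenvalue (Section 6).

A non-vanishing condition on the coupling also underlies the non-perturbative *classical* theory of [16].

## 2. Model and results

### Reservoirs

For $j=1,\dots,M$, let $\mathfrak K_j$ be a separable Hilbert space with a conjugation, and let $\mathfrak h_j=L^2(\mathbb R,du;\mathfrak K_j)$. On $\mathfrak h_j$ put
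$$\bar g(u)=\overline{g(-u)},\qquad g_t=e^{itu}g,\qquad k=\beta_j(u-\mu_j),\qquad \rho=(1+e^{-k})^{-1}.$$
Here $0<\beta_j<\infty$. The operator $\mu_j$ on $\mathfrak K_j$ (chemical potential times charge) is bounded and self-adjoint, and it anticommutes with the conjugation. It is zero for bosons, and in [1, 2].

Let $\mathcal F$ be the tensor product of the Bose or Fermi Fock spaces over the $\mathfrak h_j$, with
$$a(g)a^*(f)-\epsilon_{ij}\,a^*(f)a(g)=\langle g,f\rangle\qquad(g\in\mathfrak h_i,\ f\in\mathfrak h_j).$$
We have $\epsilon_{jj}=1$ for bosons and $\epsilon_{jj}=-1$ for fermions. Distinct reservoirs commute ($\epsilon_{ij}=1$), except that two Fermi reservoirs are also allowed to anticommute. Let $N_j$ be the number operators, $N=\sum_jN_j$, $\theta_j=\prod_i\epsilon_{ij}^{N_i}$ and $L=d\Gamma(u)$.

Let $\mathcal H=M_d\otimes\mathcal F$, with the normalized Hilbert–Schmidt product on the matrices $M_d$. Let $\Omega=1\otimes\mathrm{vac}$ and $\omega=\langle\Omega,\cdot\,\Omega\rangle$. The von Neumann algebra $\mathfrak M$ is generated by $M_d$, acting on the left, and by the fields
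$$\varphi(g)=a^*(\rho^{1/2}g)+a(\rho^{1/2}\bar g).$$
The free reservoir dynamics is $\tau_0^t(\varphi(g))=\varphi(g_t)$. The modular operator of $\omega$ is $\Delta=e^{-d\Gamma(k)}$, and the modular group is $\varsigma^\eta(\varphi(g))=\varphi(e^{-i\eta k}g)$. Both groups fix $M_d$.

This is the usual glued thermal representation. A physical field $a(v)+a^*(v)$ with $v\in L^2(\mathbb R_+;\mathfrak K_j)$ corresponds to $\varphi(f)$ with $f=\bar f$. For $u>0$, one has $f=v$ for fermions and $f=\sqrt{\coth(\beta_ju/2)}\,v$ for bosons.

### Interaction

Fix finitely many form factors $f_l\in\mathfrak h_j$, $l\in\Lambda_j$. We include the system Hamiltonian $H_S$ in the perturbation:
$$V=V^*=H_S+\sum_{I\ne\emptyset}Q_I\,\varphi_I,\qquad \varphi_I={:}\prod_{l\in I}\varphi(f_l){:}\,,\qquad H_S,\,Q_I\in M_d.\tag{1}$$
The colons denote Wick ordering. Each index set $I$ contains at most one bosonic index. Our hypotheses are as follows.

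- **(A) Analyticity.** Each $f_l$ takes values in an eigenspace of $\mu_j$ and is analytic in a strip $|\mathrm{Im}\,u|<\delta_0$. For every $a>0$,
$$\sup_{|y|<\delta_0}\int e^{a|x|}\|f_l(x+iy)\|^2dx<\infty.$$
- **(N) Non-degeneracy.** For each $j$ and each $u\in\mathbb R$, the vectors $f_l(u)$, $l\in\Lambda_j$, are linearly independent.
- **(I) Irreducibility.** The only matrices commuting with $V$ are the scalars.

Conditions (A) and (I) are weaker than their counterparts in [2]. Condition (I) is necessary for relaxation, since a matrix commuting with $V$ is conserved. For the models of [2], (N) says that no form factor vanishes at a real energy.

The dynamics is $\tau^t(A)=W_t^*\tau_0^t(A)W_t$. Here $W_t=e^{itL}e^{-it(L+V)}\in\mathfrak M$ is given by its Dyson series on finite-particle vectors.

Fix $0<\delta<\min(\delta_0,\pi/\beta_1,\dots,\pi/\beta_M)$. Let $\mathcal D_j\subset\mathfrak h_j$ be the Hardy space of the strip $|\mathrm{Im}\,u|<\delta$, and let $\mathcal D=\bigcup_j\mathcal D_j$. We use three $*$-algebras, each containing $M_d$.

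- $\mathcal P$ consists of the polynomials in the fields $\varphi(g)$, $g\in\mathcal D$.
- $\mathcal P_0\subset\mathcal P$ uses only those $g$ with $e^{au}g\in\mathcal D$ for all real $a$.
- $\mathcal O_0$ is generated by the Fermi fields $\varphi(g)$ and the Bose Weyl operators $e^{i\varphi(g)}$, with $g=\bar g\in\mathcal D$.

The norm closure $\mathcal O$ of $\mathcal O_0$ is weakly dense in $\mathfrak M$. For fermions it is the usual $C^*$-algebra.

### Entropic functionals

For $A\in\mathcal P_0$, let $A^\alpha=\varsigma^{-i\alpha/2}(A)$. It is obtained by replacing each $g$ with $g^\alpha=e^{-\alpha k/2}g$. Let $W_t^\alpha$ be the Dyson series of $V^\alpha$. The Connes cocycle of [1] is $[D\omega_{-t}:D\omega]_\alpha=W_t^*W_t^{2\alpha}$. For real $\alpha$, the two-time measurement, ancilla and phase space contraction functionals of [1] are therefore
$$\mathfrak F^{\rm 2tm}_{\nu,t}(\alpha)=\omega\big(\nu_S^{1/2}W_t^{\alpha*}W_t^\alpha\nu_S^{1/2}\big),\qquad
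\mathfrak F^{\rm anc}_{\nu,t}(\alpha)=\nu(W_t^{\alpha*}W_t^\alpha),\qquad
\mathfrak F^{\rm qpsc}_{\nu,t}(\alpha)=\nu(W_t^*W_t^{2\alpha}).\tag{2}$$
Here $\nu_S$ is the density of $\nu|_{M_d}$ with respect to the normalized trace; see [1, Theorem 2.1(2)].

The first functional equals $\int e^{-\alpha s}d\mathbb P_{\nu,t}(s)$. The measure $\mathbb P_{\nu,t}$ is the law of the entropy produced in time $t$, that is, the spectral measure of $d\Gamma(k)$ in the vector $W_t\nu_S^{1/2}\Omega$. For unbounded $A$, the steady state value $\omega_+(A)$ below means $\lim_{t\to\infty}\omega(\tau^t(A))$.

### Results

**Theorem 1.** *Assume (A), (N) and (I).*

**(a) Relaxation.** *There is a state $\omega_+$ on $\mathcal O$, faithful on $M_d$, such that $\nu(\tau^t(A))\to\omega_+(A)$ as $t\to\infty$ for every normal state $\nu$ and every $A\in\mathcal O$. There is $\gamma>0$ such that*
$$\omega(D^*\tau^t(A)D)=\omega(D^*D)\,\omega_+(A)+O(e^{-\gamma t})\qquad(A,D\in\mathcal P).$$
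*If $\tau$ has a faithful normal invariant state, then that state extends $\omega_+$, and every normal state converges to it on all of $\mathfrak M$.*

**(b) Strong PREF on $\mathbb R$.** *There is a real-analytic $F:\mathbb R\to\mathbb R$ such that, for every real $\alpha$, each of $\mathfrak F^{\rm 2tm}_{\omega,t}(\alpha)$, $\mathfrak F^{\rm 2tm}_{\omega_+,t}(\alpha)$ and $\mathfrak F^{\rm anc}_{\omega_+,t}(\alpha)$ has the form*
$$e^{tF(\alpha)}\big(\kappa(\alpha)+O(e^{-\gamma_\alpha t})\big),\qquad \kappa(\alpha)>0,\quad\gamma_\alpha>0.$$
*The prefactor $\kappa$ depends on the functional. The same formula holds for $\mathfrak F^{\rm qpsc}_{\omega_+,t}$ with a complex-valued analytic $\kappa$ satisfying $\kappa(0)=1$, which is therefore non-zero outside a discrete set.*

**(c) Fluctuation theorems.** *Under both $\mathbb P_{\omega,t}$ and $\mathbb P_{\omega_+,t}$, the variable $s/t$ satisfies a full large deviation principle with rate function $\mathbb I(s)=\sup_\alpha(-\alpha s-F(\alpha))$. If the model is time-reversal invariant, then $\mathbb I(-s)=\mathbb I(s)+s$ for all $s$.*

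**(d) Strict positivity.** *Suppose that $d\ge2$, the reservoirs commute and all $\mu_j=0$. Suppose that (1) has the form $V=H_S+\sum_jV^{(j)}$, where $V^{(j)}$ involves only reservoir $j$. Suppose finally that $\beta_1\ne\beta_2$ and that, for $j=1,2$, only scalar matrices commute with both $H_S$ and $V^{(j)}$. Then $F$ is strictly convex, and the mean entropy production rate $-F'(0)$ is strictly positive.*

**Theorem 2.** *Assume only (A), and replace every $Q_I$ by $\lambda Q_I$. Call $\lambda\in\mathbb R$ good if $\tau^t(A)$ converges weakly to a scalar for every $A\in\mathcal O$. If one $\lambda$ is good, then every $\lambda$ outside a closed discrete set is good. At each good $\lambda$, the exponential estimate in (a) holds, and the asymptotics in (b) hold for $\alpha$ near $0$.*

Under their golden rule hypotheses, the weak coupling theorems cited above supply a good $\lambda$.

**Examples covered by Theorem 1.**

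1. *The Ohmic spin–boson model.* Take $V=\varepsilon\sigma_z+\varepsilon'\sigma_x+\lambda\sigma_z\sum_j\varphi(f_j)$ with $\lambda\varepsilon'\ne0$ and spectral density $|v(u)|^2=ue^{-u^2/u_c^2}$. Then $f_j(u)=\sqrt{u\coth(\beta_ju/2)}\,e^{-u^2/2u_c^2}$ satisfies (A) and (N). At equal temperatures there is a faithful normal KMS state [7, 17], so (a) is return to equilibrium. At unequal temperatures, (d) applies.
2. *The spin–fermion models of [2]* with nowhere vanishing form factors, for every $\lambda\ne0$.
3. *The Anderson and Kondo models* with linearly dispersing leads and a nowhere vanishing form factor satisfying (A). The interaction, the non-zero coupling and the voltage bias are arbitrary. The leads anticommute, and the Jordan–Wigner sign of the dot is absorbed into the $Q_I$.

The proof gives no lower bound on $\gamma$. It does not cover zero temperature or non-analytic form factors.

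## 3. Transfer semigroups

Sections 3 and 4 use neither (N) nor (I).

### 3.1 The deformed Fock space

For $g\in\mathcal D$ put $g^\pm(u)=g(u\pm i\delta)$ and $|g|=\|g^+\|+\|g^-\|$. Let $c(g,f)=\omega(\varphi(g)\varphi(f))=\langle\bar g,\rho f\rangle$. Shifting the contour gives
$$c(g,f)=\langle(\rho\bar g)^-,f^+\rangle,\qquad c(f,g)=\langle((1-\rho)\bar g)^-,f^+\rangle.\tag{3}$$
Since $(f_t)^+=e^{-\delta t}e^{itu}f^+$, it follows that $c(g,f_t)=O(e^{-\delta|t|})$.

Let $\mathcal X$ be a second copy of $\mathcal H$. Identify $\mathcal P$ with a dense subspace of $\mathcal X$ by
$$m\,{:}\varphi(g_1)\cdots\varphi(g_n){:}\ \longmapsto\ m\otimes a^*(g_1^+)\cdots a^*(g_n^+)\,\mathrm{vac}.$$
Then $\omega(X)=\langle\mathbf 1,X\rangle$. Put $\partial_g=a((\rho\bar g)^-)$. For $g\in\mathcal D_j$ and $X\in\mathcal P$, Wick's theorem and (3) give
$$\begin{aligned}
\varphi(g)X&=a^*(g^+)X+\partial_gX,\\
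X\varphi(g)&=a^*(g^+)\theta_jX+\theta_j\,a\big(((1-\rho)\bar g)^-\big)X,\\
\tau_0^tX&=e^{t(iL-\delta N)}X.
\end{aligned}\tag{4}$$
Each $\theta_j$ acts on $\mathcal P$ as an automorphism. Annihilation operators are twisted derivations:
$$a(\phi)(XY)=(a(\phi)X)\,Y+\theta_j(X)\,a(\phi)Y\qquad(\phi\in\mathfrak h_j).\tag{5}$$

For $D,D'\in\mathcal P$, the functional $X\mapsto\omega(DXD')$ involves only finitely many particle sectors, so it is continuous on $\mathcal X$. The functionals $\omega(D\,\cdot\,)$ with $D\in\mathcal P_0$ are dense in $\mathcal X^*$. This follows from (4) by induction on the particle number, because the vectors $(\rho\bar g)^-$ are dense in $\mathfrak h_j$.

### 3.2 An algebra containing the Dyson series

Let $\mathcal Y\subset\mathcal X$ be the Fréchet space defined by the norms $\|X\|_R=\|R^NX\|$, $R\ge1$. For $A\in\mathcal P$ and $r\ge1$ let
$$|A|_r=\inf\sum\|m\|\,r^n\sqrt{n_b!}\;|g_1|\cdots|g_n|.$$
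The infimum is over representations $A=\sum m\,\varphi(g_1)\cdots\varphi(g_n)$, and $n_b$ counts the Bose fields in each monomial. From (4), the standard bounds on $a$ and $a^*$, and the inequality $(p+q)!\le2^{p+q}p!\,q!$, we get
$$|AD|_r\le|A|_{2r}|D|_{2r},\qquad \|AX\|_R,\ \|XA\|_R\le|A|_{CR}\,\|X\|_{2R}.\tag{6}$$

Hence the completion $\mathcal E$ of $\mathcal P$ is a $*$-algebra, and $\mathcal Y$ is a continuous $\mathcal E$-bimodule. We write $A$ also for $A\mathbf 1\in\mathcal Y$. By the same bound, $\mathcal E$ acts on $\bigcap_R\mathrm{Dom}\,R^N$ in the physical space $\mathcal H$. The maps $\theta_j$ and $\tau_0^t$, $t\in\mathbb R$, act continuously on $\mathcal E$ and on $\mathcal Y$. The algebra $\mathcal O_0$ is dense in $\mathcal E$.

Call a polynomial *admissible* if it has the form (1) with form factors in $\mathcal D$. It need not be self-adjoint. For admissible $V$, the $n$-th term of the Dyson series has $|\cdot|_r$ at most $C^n/\sqrt{n!}$, locally uniformly in $t$. So the solution $W_t[V]$ of
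$$\dot W_t=-i\tau_0^t(V)W_t,\qquad W_0=1,$$
and its inverse are $C^1$ functions with values in $\mathcal E$. They depend analytically on the matrices and form factors. Moreover $W_{t+s}=\tau_0^t(W_s)W_t$ and $W_t[V]^*=W_t[V^*]^{-1}$.

We define partial derivatives $V_l=\sum_{I\ni l}\pm Q_I\varphi_{I\setminus\{l\}}$, with signs chosen so that
$$a(\phi)V=\sum_{l\in\Lambda_j}\langle\phi,f_l^+\rangle V_l\qquad(\phi\in\mathfrak h_j).$$

### 3.3 The semigroups

An admissible pair $(V',V'')$ defines a group $T$ and an operator $B$ on $\mathcal Y$:
$$T_tX=W_t[V']^{-1}\,\tau_0^t(X)\,W_t[V''],\qquad BX=i(V'X-XV'').\tag{7}$$
For $\theta$ in the finite group generated by the $\theta_j$, the *twist* $T^\theta$ and the operator $B^\theta$ are those of the pair $(\theta V',V'')$. Twists are needed only when the interaction is odd in some Fermi fields.

The *transfer semigroup* $T^\alpha$ is that of the pair $(V^{-\alpha},V^\alpha)$. For real $\alpha$,
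$$T^\alpha_tX=W_t^{\alpha*}\,\tau_0^t(X)\,W_t^\alpha .$$
In particular $T^0=\tau$.

**Lemma 3.** *For $t\ge0$, $T_t$ extends to a $C_0$-semigroup on $\mathcal X$. The operator $e^{\delta tN/2}T_t$ is bounded, locally uniformly in $t$, and is norm-analytic in the matrices and form factors.*

*Proof.* The operator $B$ is a finite sum of terms, each of which changes $N$ by a fixed amount and is bounded relative to $(N+1)^{1/2}$. For $X\in\mathcal Y$, the function $\tau_0^{-t}T_tX$ has derivative $\tau_0^{-t}BT_tX$. So on bounded time intervals, $Y=e^{\delta tN/2}T_tX$ satisfies
$$\tfrac{d}{dt}\|Y\|^2\le-\delta\|N^{1/2}Y\|^2+C\|Y\|\,\|(N+1)^{1/2}Y\|\le C'\|Y\|^2 .$$
This proves the bound, locally uniformly in the parameters. Strong continuity and analyticity extend from the dense subspace $\mathcal Y$. ∎

In particular, $\|(N+1)^{1/2}T_t\|\le Ct^{-1/2}$ on bounded time intervals, and $R^NT_t$ is bounded once $t$ is large. Eigenvectors of $T_t$ with non-zero eigenvalue therefore lie in $\mathcal Y$. Large-time estimates for $T_t$ in $\mathcal X$ hold in every norm $\|\cdot\|_R$ as well.

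Let $T,\tilde T$ belong to two admissible pairs. Let $O$ be a continuous operator on $\mathcal Y$, and put $O_s=\tau_0^{-s}O\tau_0^s$. Differentiating the Dyson factors in (7) gives
$$\tfrac{d}{ds}\,\tilde T_sO_sT_{-s}X=\tilde T_s(\tilde BO_s-O_sB)T_{-s}X\qquad(X\in\mathcal Y).\tag{8}$$
Take $O=a(\phi)$ with $\phi\in\mathfrak h_j$, take $\tilde T=T^{\theta_j}$, and use (5). Writing $f'_l,f''_l$ for the form factors of $V',V''$, and $f_{l,s}$ for $(f_l)_s$, we obtain the *pull-through formula*
$$\begin{aligned}
a(\phi)T_tX={}&e^{-\delta t}\,T_t^{\theta_j}a(\phi_{-t})X\\
&+i\sum_{l\in\Lambda_j}\int_0^tT_s^{\theta_j}\Big[\langle\phi,(f'_{l,s})^+\rangle\,V'_l\,T_{t-s}X-\langle\phi,(f''_{l,s})^+\rangle\,\theta_j(T_{t-s}X)\,V''_l\Big]ds.
\end{aligned}\tag{9}$$

## 4. Quasi-compactness

The growth bound of a semigroup is $\lim t^{-1}\log\|T_t\|$. The essential growth bound is defined in the same way, using the distance from $T_t$ to the compact operators.

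**Proposition 4.** *Given an admissible pair, let $P_*$ be the largest growth bound among its twists. Every twist has essential growth bound at most $P_*-\delta$.*

*Proof.* After replacing $V'$ by $\theta V'$, it suffices to treat $T$. Let $(e_i)$ be a union of orthonormal bases of the $\mathfrak h_j$. Let $p_n$ be the projection onto states with at most $n$ particles, all in the span of $e_1,\dots,e_n$. It has finite rank, and
$$1-p_n\le N/n+\sum_{i>n}a^*(e_i)a(e_i).$$

Fix $t>0$ and $X\in\mathcal Y$. Apply (9) with $\phi=e_i$ and take the $\ell^2$ norm over $i>n$. Since $((e_i)_{-t})$ is again an orthonormal basis, the first term contributes at most
$$e^{-\delta t}\max_\theta\|T_t^\theta\|\,\|N^{1/2}X\|.$$
By Lemma 3 and Minkowski's inequality, the integral contributes at most
$$C_t\|X\|\sum_f\int_0^t(t-s)^{-1/2}\Big(\sum_{i>n}|\langle e_i,(f_s)^+\rangle|^2\Big)^{1/2}ds,$$
where $f$ runs over the form factors. The coefficient of $\|X\|$ tends to zero as $n\to\infty$, by dominated convergence. Also $n^{-1/2}\|N^{1/2}T_t\|\to0$.

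Replacing $X$ by $T_1X$, we conclude that
$$\limsup_{n\to\infty}\|(1-p_n)T_{t+1}\|\le e^{-\delta t}\max_\theta\|T_t^\theta\|\,\|N^{1/2}T_1\|.\qquad∎$$

Call $T$ *quasi-compact* if its essential growth bound is smaller than its growth bound $P$. In that case the spectrum of the generator on the line $\mathrm{Re}\,z=P$ is finite and non-empty. Its spectral projection $\Pi$ has finite rank, and $T_t(1-\Pi)=O(e^{(P-\gamma)t})$ for some $\gamma>0$ [18, §V.3]. We say that $T$ *has a gap* if, in addition, $\Pi$ has rank one and $T_t\Pi=e^{tP}\Pi$.

By *matrix elements* we mean the functions $\omega(D\,T_tA)$, with $D\in\mathcal P_0$ and $A$ in a fixed dense subspace of $\mathcal X$. We use three facts. The first two hold because $e^{-tP}T_t\Pi$ is an exponential polynomial with imaginary exponents. The third is analytic perturbation theory for $T_1$.

- **(Q1)** A quasi-compact semigroup has a matrix element that is not $o(e^{tP})$. Hence, by Proposition 4, if all matrix elements of all twists are $O(e^{tP'})$, then $P_*\le P'$.
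- **(Q2)** If $T$ is quasi-compact and $e^{-tP}\omega(D\,T_tA)$ converges to a function of $D$ times a function of $A$, then $T$ has a gap.
- **(Q3)** If $T$ has a gap, then $T_t=e^{tz}(\Pi+O(e^{-\gamma t}))$ uniformly for nearby complex parameters, with $z$ and $\Pi$ analytic in these parameters.

**Corollary 5.** *For real $\alpha$, the semigroup $T=T^\alpha$ is quasi-compact, with finite growth bound $P=P(\alpha)$. There is $p$ such that for every $R$ and some $R'$,*
$$\|T_t^\theta X\|_R\le C_R(1+t)^pe^{tP}\|X\|_{R'}\qquad(t\ge0,\ \text{all }\theta).\tag{10}$$

*Proof.* Since $(W_t^{-\alpha})^*W_t^\alpha=1$, the Cauchy–Schwarz inequality gives $1\le\omega(T_t^{-\alpha}\mathbf 1)\,\omega(T_t^\alpha\mathbf 1)$. Hence $P(\alpha)>-\infty$. For $A,D\in\mathcal P$, the same inequality gives
$$|\omega(D\,T_t^\theta A)|^2\le\omega\big(D\,\theta(T_t\mathbf 1)\,D^*\big)\;\omega\big(T_t(A^*A)\big).$$
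By (Q1), $P_*=P$. So each twist either has a smaller growth bound or is quasi-compact with growth bound $P$. In both cases $\|T_t^\theta\|\le C(1+t)^pe^{tP}$. Then (10) follows from Lemma 3 for large $t$, and from (6) for bounded $t$. ∎

## 5. Leading eigenfunctionals are faithful

From now on we assume (A), (N) and (I).

### 5.1 Future and past

Call a linear map from $\mathcal D_j$ to $\mathbb C$ or to $\mathcal Y$ *forward* if it is a finite sum of maps of the forms
$$g\mapsto c(g,f_l^a)\,b,\qquad g\mapsto\int_0^\infty c(g,f^a_{l,s})\,v(s)\,ds.\tag{11}$$
Here $l\in\Lambda_j$, $a\in\mathbb R$, $b$ is constant, and $v$ is continuous and polynomially bounded in each norm. Call $X\in\mathcal Y$ *causal* if $g\mapsto\partial_gX$ is forward on every $\mathcal D_j$.

The causal vectors form a linear space containing $M_d$. This space is invariant under $\theta_j$ and $\partial_g$, because these operators commute with every $\partial_{g'}$ up to sign. By (5), it is also invariant under left and right multiplication by polynomials in the fields $\varphi(f_l^a)$.

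*Every $h$ satisfying $T^a_{t_1}h=e^{t_1P(a)}h$, for some real $a$ and some $t_1>0$, is causal.* To see this, note that $e^{sP(a)}T^a_{-s}h$ is periodic in $s$, hence bounded in $\mathcal Y$. Apply (9) with $X=T^a_{-t}h$ and $\phi=(\rho\bar g)^-$, and let $t\to\infty$. By (10), the first term vanishes and the integral converges to a sum of terms of the form (11).

**Lemma 6.** *Let $v_l$, $l\in\Lambda_j$, be continuous, polynomially bounded scalar functions, and let $\alpha\in\mathbb R$.*

*(i) If $\sum_l\int_{\mathbb R}c(g,f_{l,s})v_l(s)\,ds=0$ for all $g\in\mathcal D_j$, then every $v_l$ vanishes.*

*(ii) If $g\mapsto\sum_l\int_{-\infty}^0c(g,f^\alpha_{l,s})v_l(s)\,ds$ is forward, then every $v_l$ vanishes on $(-\infty,0]$.*

*Proof.* On $f_l$, the operators $k$ and $\rho$ act as scalar functions $k_l(u)=\beta_ju+\mathrm{const}$ and $\rho_l(u)>0$. For $g=(\bar f_{l'})_{-t}$ we have
$$c(g,f^a_{l,s})=\int e^{i(t+s)u}\,\langle f_{l'}(u),f_l(u)\rangle\,\rho_l(u)\,e^{-ak_l(u)/2}\,du .$$
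By (A), this is the Fourier transform of a Schwartz function. By (N), the smooth matrix $\big(\langle f_{l'}(u),f_l(u)\rangle\rho_l(u)\big)_{l',l}$ is invertible for every real $u$.

Take the Fourier transform of the hypothesis in $t$, and multiply by the inverse matrix. Write $\hat v(u)=\int e^{ius}v(s)\,ds$. In case (i) we get $\hat v_l=0$. In case (ii), restrict $v_l$ to $(-\infty,0]$. For each $l$ we get an identity of distributions
$$\hat v_l(u)=\sum_ie^{a_iu}\big(b_i+\hat w_i(u)\big).$$
The sum is finite, the $a_i$ are real, and the $w_i$ are polynomially bounded and supported in $[0,\infty)$.

The left side is the boundary value of a function holomorphic in the lower half-plane. The right side is the boundary value of a function holomorphic in the upper half-plane. By the edge-of-the-wedge theorem, they define one entire function $\Phi$. For some $a$ and $q$,
$$|\Phi(x+iy)|\le Ce^{a|x|}(1+|y|^{-q}).$$
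The sub-mean-value inequality for $\log|\Phi|$ on unit discs improves this to $|\Phi(x+iy)|\le C'e^{a|x|}$.

Thus $\Phi$ has exponential type and is bounded on the imaginary axis. It is also bounded for $y\le-1$, where it equals $\hat v_l$. The Phragmén–Lindelöf theorem, applied in the two upper quadrants with vertex $-i$, shows that $\Phi$ is bounded, hence constant. Since $\Phi(-iy)\to0$ as $y\to+\infty$, we get $\Phi=0$. ∎

### 5.2 The faithfulness statement

Let $K$ be the closure in $\mathcal X$ of the finite sums $\sum A_i^*A_i$ with $A_i\in\mathcal E$. Let $K'\subset\mathcal X^*$ be the set of functionals that are non-negative on $K$. It contains $\omega(D\,\cdot\,D^*)$ for every $D\in\mathcal P$.

By polarization, both cones span dense subspaces. In particular $K\cap(-K)=\{0\}$. For real $\alpha$ and $t\ge0$, the operator $T_t^\alpha$ preserves sums of squares, so it preserves $K$.

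**Proposition 7.** *Let $\alpha\in\mathbb R$, $T=T^\alpha$ and $t_0>0$. Let $0\ne\ell\in K'$ satisfy $\ell\circ T_{t_0}=e^{t_0P}\ell$. Put*
$$\ell_r=\ell\circ T_{-r},\qquad \mathcal Z(\ell)=\{X\in\mathcal Y:\ \ell(AX)=0\text{ for all }A\in\mathcal E\}.$$

*(i) For some $r\ge0$, $\ell_r$ is faithful on $M_d$.*

*(ii) If $\ell$ is faithful on $M_d$, then $\mathcal Z(\ell)$ contains no non-zero causal vector.*

*Proof.* For $nt_0\ge r$ we have $\ell_r=e^{-nt_0P}\ell\circ T_{nt_0-r}$. So each $\ell_r$ satisfies the same hypotheses as $\ell$, and $\|\ell_r\|\le Ce^{-rP}$. The space $\mathcal Z=\mathcal Z(\ell)$ is a closed left $\mathcal E$-module.

**Step 1. If $X\in\mathcal Z$ and $g\in\mathcal D_j$, then**
$$\ell(\partial_gX)=i\sum_{l\in\Lambda_j}\int_0^\infty c(g,f^\alpha_{l,-r})\;\ell_r\big(\theta_j(T_r^{\theta_j}X)\,V_l^\alpha\big)\,dr.\tag{12}$$

From $a^*(g^+)Y=\varphi(g)Y-\partial_gY$ and (5) we get
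$$B\,a^*(g^+)Y=a^*(g^+)B^{\theta_j}Y+A_gY-i\,\theta_j(Y)\,\partial_gV^\alpha,$$
where $A_g\in\mathcal P$ does not depend on $Y$. By (7), $T_{-r}(A\,T_r^{\theta_j}X)\in\mathcal EX\subset\ker\ell$ for every $A\in\mathcal P$. So the term $A_g$ drops out of (8), which gives
$$\tfrac{d}{dr}\,\ell_r\big(a^*((g_r)^+)\,T_r^{\theta_j}X\big)=i\,\ell_r\big(\theta_j(T_r^{\theta_j}X)\,\partial_{g_r}V^\alpha\big).$$
By (10), the function being differentiated is $O((1+r)^pe^{-\delta r})$. At $r=0$ it equals $\ell(\varphi(g)X)-\ell(\partial_gX)=-\ell(\partial_gX)$. Integrating over $r\ge0$ gives (12).

**Step 2. If $X\in\mathcal Z$ is causal, then $\partial_gX\in\mathcal Z$ and $\theta_j(X)V_l^\alpha\in\mathcal Z$, for all $g\in\mathcal D_j$ and $l\in\Lambda_j$.**

Let $A\in\mathcal P$, and apply (12) to $AX\in\mathcal Z$. By (5), the left side is $\ell(\theta_j(A)\,\partial_gX)$, which is forward in $g$. The right side has the form considered in Lemma 6(ii). Hence each function $r\mapsto\ell_r(\theta_j(T_r^{\theta_j}(AX))V_l^\alpha)$ vanishes, and so does the left side. At $r=0$ we obtain $\ell(\theta_j(A)\theta_j(X)V_l^\alpha)=0$. As $A$ is arbitrary, both claims follow.

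**Step 3. Proof of (ii).** Let $X\in\mathcal Z$ be causal. By Step 2 and induction, all vectors $A\,\partial_{g_1}\cdots\partial_{g_n}X$ with $A\in\mathcal P$ lie in $\mathcal Z$. Let $\mathcal Z_1$ be their closed span in $\mathcal Y$.

This space is invariant under $\partial_g$ and under left multiplication by $\varphi(g)$. By (4) and density, it is invariant under all $a(\phi)$ and $a^*(\phi)$, hence under $N$. It is then invariant under the vacuum projection
$$1_{\{N=0\}}=\sum_{n\ge0}(-1)^n\binom Nn,$$
since this series converges strongly on $\mathcal Y$.

If $X\ne0$, then some $m=1_{\{N=0\}}a(\phi_1)\cdots a(\phi_n)X$ is a non-zero matrix in $\mathcal Z$. Then $\ell(m^*m)=0$, contradicting faithfulness.

**Step 4. Let $q$ be the kernel projection of the density matrix of $\ell|_{M_d}$. Then $q\ne1$, and $q$ commutes with every $Q_I$.**

By Cauchy–Schwarz, $\mathcal Z\cap M_d=M_dq$. If $q=1$, then $\mathbf 1\in\mathcal Z$ and so $\ell=0$, which is excluded.

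Suppose a polynomial $X=\sum_Im_I\varphi_I^\alpha$ lies in $\mathcal Z$. It is causal, so by Step 2, $\partial_gX=\sum_lc(g,f_l^\alpha)X_l\in\mathcal Z$ for all $g$. The functionals $c(\cdot,f_l^\alpha)$ are linearly independent, so each partial derivative $X_l$ lies in $\mathcal Z$. By induction on the degree, $m_I\in\mathcal Z$ for $I\ne\emptyset$. Since $\mathcal Z$ is a left module, $m_\emptyset\in\mathcal Z$ as well.

Step 2 gives $qV_l^\alpha\in\mathcal Z$. By the preceding paragraph $qQ_I\in M_dq$, that is, $qQ_I(1-q)=0$. The span of the $Q_I$ is closed under adjoints, because $V=V^*$ and the Wick monomials are linearly independent. Hence $[q,Q_I]=0$.

**Step 5. Proof of (i).** The density matrix of $\ell_r|_{M_d}$ is $C^1$ in $r$. On an open interval where its rank is maximal, its kernel projection $q_r$ is $C^1$.

For $m\in M_d$, differentiate the identity $\ell_r(mq_r)=0$:
$$\ell_r(m\dot q_r)-i\ell_r(V^{-\alpha}mq_r)+i\ell_r(mq_rV^\alpha)=0 .$$
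The middle term vanishes. By Step 4, applied to $\ell_r$, the last term equals $i\ell_r(mq_rH_S)$. Hence $(\dot q_r+iq_rH_S)(1-q_r)=0$. Adding the adjoint equation and using $\dot q_r=\dot q_rq_r+q_r\dot q_r$ gives $\dot q_r=i[H_S,q_r]$.

By Step 4 and analyticity in time, $q_r$ therefore lies in the commutant $\mathcal C$ of all the matrices $e^{itH_S}Q_Ie^{-itH_S}$, $t\in\mathbb R$. This $*$-algebra is invariant under $[H_S,\cdot\,]$, so it is spanned by elements $x$ with $[H_S,x]=\xi x$ for some real $\xi$.

For such an $x\ne0$, the matrix $x^*x$ commutes with $H_S$ and with all $Q_I$. By (I) it is a scalar, so $x$ is invertible. Then $x^{-1}H_Sx=H_S+\xi$ forces $\xi=0$, and $x$ is a scalar by (I). Thus $\mathcal C=\mathbb C$. Since $q_r\ne1$, we conclude that $q_r=0$. ∎

## 6. The Perron–Frobenius theorem

**Theorem 8.** *For every real $\alpha$, the semigroup $T^\alpha$ has a gap. Its leading projection is $X\mapsto\ell_\alpha(X)h_\alpha$, with $h_\alpha\in K$ and $\ell_\alpha\in K'$. The functional $\ell_\alpha$ is faithful on $M_d$, and $\ell_\alpha(h_a)>0$ for all real $\alpha$ and $a$.*

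*Proof.* **Step 1. Strict positivity of the pairing.** Let $\ell$ be as in Proposition 7, and faithful on $M_d$. Let $0\ne h\in K$ satisfy $T^a_{t_1}h=e^{t_1P(a)}h$. We claim that $\ell(h)>0$.

If $A\in\mathcal P$ and $X$ is a sum of squares in $\mathcal E$, then
$$|\ell(AX)|^2\le\ell(AXA^*)\,\ell(X).$$
By (6), both sides are continuous in the norm $\|X\|_4$. Approximate $h$ in $\mathcal X$ by sums of squares, and apply a fixed high power of $e^{-t_1P(a)}T^a_{t_1}$. By Lemma 3, this gives sums of squares converging to $h$ in $\|\cdot\|_4$. So the inequality holds for $X=h$.

If $\ell(h)=0$, it follows that $h\in\mathcal Z(\ell)$. Since $h$ is causal, this contradicts Proposition 7(ii).

When $a=\alpha$, the claim holds without assuming faithfulness. Indeed, $\ell(h)=\ell_r(T^\alpha_rh)$, and we may choose $r$ by Proposition 7(i).

**Step 2. Simplicity.** Fix $t_0>0$ and let $S=e^{-t_0P}T^\alpha_{t_0}$. It has spectral radius $1$ and a smaller essential spectral radius. For $X\in K$, $\nu\in K'$ and $|z|>1$, the Neumann series gives
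$$|\nu((z-S)^{-1}X)|\le\nu((|z|-S)^{-1}X).$$
The resolvent has a pole on the unit circle, and both cones span dense subspaces. So it has a pole at $1$, of some order $n$.

Let $\Gamma=\lim_{x\downarrow1}(x-1)^n(x-S)^{-1}$. It is non-zero, preserves $K$, and satisfies $S\Gamma=\Gamma S=\Gamma$. Choose $X\in K$ and $\nu\in K'$ with $\Gamma X\ne0$ and $\nu\circ\Gamma\ne0$. Step 1 gives $\nu(\Gamma^2X)>0$. Since $\Gamma^2=0$ whenever $n\ge2$, we have $n=1$. So $\Gamma$ is the spectral projection onto $\ker(S-1)$.

The closed pointed cone $K_1=K\cap\ker(S-1)=\Gamma K$ spans this finite-dimensional eigenspace. Its real span $\mathcal V$ satisfies $\mathcal V\cap i\mathcal V=\{0\}$, because the elements of $K'$ are real on $\mathcal V$ and separate points.

Suppose that $\dim\mathcal V\ge2$. Then $K_1$ has a non-zero boundary point $h$. There is a non-zero supporting functional $\psi$ on $\mathcal V$, with $\psi\ge0$ on $K_1$ and $\psi(h)=0$. Extend $\psi$ complex-linearly. Then $\ell=\psi\circ\Gamma$ is a non-zero $S$-invariant element of $K'$ with $\ell(h)=0$, contradicting Step 1.

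So $1$ is an algebraically simple eigenvalue of $S$, with an eigenvector $h_\alpha\in K$.

**Step 3. No other peripheral eigenvalue.** The line $\mathbb Ch_\alpha$ is invariant under the semigroup. Positivity forces $T^\alpha_th_\alpha=e^{tP}h_\alpha$. If the generator had another eigenvalue $P+i\xi$ with $\xi\ne0$, then Step 2 would fail for $t_0=2\pi/|\xi|$. Hence $T^\alpha$ has a gap.

The projection $\lim_te^{-tP}T_t^\alpha$ preserves $K$, so $\ell_\alpha\in K'$. All the functionals $\ell_\alpha\circ T^\alpha_{-r}$ are multiples of $\ell_\alpha$, so $\ell_\alpha$ is faithful on $M_d$ by Proposition 7(i). Step 1 now gives $\ell_\alpha(h_a)>0$. ∎

## 7. Proofs of Theorem 1(a)–(c) and Theorem 2

**Part (a).** We have $T_t^0\mathbf 1=\mathbf 1$ and $\ell_0(\mathbf 1)>0$. Hence $P(0)=0$, and we may take $h_0=\mathbf 1$. Put $\omega_+=\ell_0$. Theorem 8 gives
$$\omega(D^*\tau^t(A)D')=\omega(D^*D')\,\omega_+(A)+O(e^{-\gamma t})\qquad(A\in\mathcal E,\ D,D'\in\mathcal P).$$
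The space $\mathcal P\Omega$ is dense in $\mathcal H$, and $\tau^t$ is isometric. So $\tau^t(A)\to\omega_+(A)$ $\sigma$-weakly, first for $A\in\mathcal O_0$ and then for $A\in\mathcal O$.

Suppose that $\Omega_+$ is a cyclic and separating vector representing an invariant state. The unitary group $A\Omega_+\mapsto\tau^t(A)\Omega_+$ converges weakly to the projection onto $\Omega_+$ on the dense set $\mathcal O\Omega_+$, hence everywhere. Since $\mathfrak M'\Omega_+$ is dense, $\tau^t(A)\to\langle\Omega_+,A\Omega_+\rangle$ $\sigma$-weakly for all $A\in\mathfrak M$.

**Part (b).** Put $F(\alpha)=P(\alpha)$. It is real-analytic by (Q3). By Theorem 8,
$$W_t^{\alpha*}W_t^\alpha=T_t^\alpha\mathbf 1=e^{tF(\alpha)}\big(\ell_\alpha(\mathbf 1)h_\alpha+O(e^{-\gamma_\alpha t})\big)\quad\text{in }\mathcal X,$$
with $\ell_\alpha(\mathbf 1)>0$. For the ancilla functional in (2), the remaining factor is $\omega_+(h_\alpha)=\ell_0(h_\alpha)>0$.

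For the two-time functionals, the remaining factor is $\omega(mh_\alpha m)$ with $m=\nu_S^{1/2}$. This matrix is invertible for $\nu=\omega$ and for $\nu=\omega_+$. If the factor vanished, Cauchy–Schwarz would give $\omega(Dh_\alpha m)=0$ for all $D\in\mathcal P$, and hence $h_\alpha=0$. So it is positive.

Finally, let $G^\alpha$ be the semigroup of the pair $(V,V^{2\alpha})$, so that $\mathfrak F^{\rm qpsc}_{\omega_+,t}(\alpha)=\omega_+(G_t^\alpha\mathbf 1)$. Since $c(g^\alpha,f^\alpha)=c(g,f)$, comparing the Dyson series term by term gives
$$\omega\big(D^\alpha\,(G^\alpha)^\theta_tA^\alpha\big)=\omega\big(D\,(T^\alpha)^\theta_tA\big)\qquad(A,D\in\mathcal P_0).$$
By (Q1), Proposition 4 and (Q2), $G^\alpha$ has growth bound $F(\alpha)$ and has a gap. By (Q3), the resulting prefactor is analytic in $\alpha$. It equals $1$ at $\alpha=0$.

**Part (c).** The large deviation principles follow from (b) and the Gärtner–Ellis theorem. Time-reversal invariance gives the finite-time identity $\mathfrak F^{\rm 2tm}_{\omega,t}(\alpha)=\mathfrak F^{\rm 2tm}_{\omega,t}(1-\alpha)$ [1, Proposition 2.3]. This holds for either statistics: the KMS condition gives $\mathfrak F^{\rm 2tm}_{\omega,t}(\alpha)=\mathfrak F^{\rm 2tm}_{\omega,-t}(1-\alpha)$, and time reversal exchanges $t$ and $-t$. Hence $F(\alpha)=F(1-\alpha)$, which yields the symmetry of $\mathbb I$. ∎

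**Proof of Theorem 2.** For every real $\lambda$, the semigroup $T=T^0$ is quasi-compact by Corollary 5. It fixes $\mathbf 1$, and its matrix elements with $A\in\mathcal O_0$ are bounded. So its growth bound is $0$. By (Q2) and the proof of (a), $\lambda$ is good exactly when $T$ has a gap. Equivalently, the operator induced by $T_1$ on $\mathcal X/\mathbb C\mathbf 1$ has no eigenvalue of modulus one.

Fix $\lambda_0$. For $\lambda$ near $\lambda_0$, the spectrum of this operator outside a suitable circle of radius less than one is that of a finite matrix $C(\lambda)$, analytic in $\lambda$. For real $\lambda$, its eigenvalues $z_i$ satisfy $|z_i|\le1$. So $\lambda$ is bad exactly when
$$\det\big(1-C(\lambda)\otimes\overline{C(\lambda)}\big)=\prod_{i,i'}(1-z_i\bar z_{i'})=0 .$$
Thus the bad set is locally the zero set of a real-analytic function. Its set of accumulation points is both open and closed, so the bad set is discrete or is all of $\mathbb R$.

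At a good $\lambda$, the gap gives the exponential estimate. Fact (Q3) gives the asymptotics near $\alpha=0$, where all prefactors are close to $1$. The leading exponents of $G^\alpha$ and $T^\alpha$ agree because $\omega(G^\alpha_t\mathbf 1)=\omega(T^\alpha_t\mathbf 1)$. ∎

## 8. Proof of Theorem 1(d)

The function $F$ is convex and analytic, with $F(0)=0$. Also $F(1)=0$, because $\mathfrak F^{\rm 2tm}_{\omega,t}(1)=\|\Delta^{1/2}W_t\Omega\|^2=1$. So it suffices to exclude $F\equiv0$. Assume that $F\equiv0$.

**Step 1. An intertwiner.** Apply (Q3) to $G^\alpha$ near $\alpha=0$. For small real $\eta$, the unitaries $W_n^*\varsigma^\eta(W_n)=G_n^{i\eta}\mathbf 1$ converge in $\mathcal Y$ as $n\to\infty$. The limit $w_\eta$ is analytic in $\eta$, with $w_0=\mathbf 1$, and
$$W_t^*\,\tau_0^t(w_\eta)\,\varsigma^\eta(W_t)=w_\eta.\tag{13}$$

Fix $j$ and put $\theta=\theta_j$. Define
$$U=w_\eta\,\varsigma^\eta(W_{\beta_j\eta})^*,\qquad \tilde V=\varsigma^\eta\tau_0^{\beta_j\eta}(V).$$
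The interaction $\tilde V$ satisfies (A), (N) and (I), and has the same term $V^{(j)}$ as $V$. Let $\tilde\tau$ and $\tilde\omega_+$ be its dynamics and steady state. Let $\tilde T$ be the semigroup of the pair $(V,\tilde V)$. The cocycle identity for $W$ and (13) give $\tilde T_tU=U$.

By Corollary 5 at $\eta=0$ and norm continuity, $\|\tilde T_s^\theta\|\le Ce^{\delta s/2}$ uniformly for small $\eta$. Letting $t\to\infty$ in (9), we obtain, for $g\in\mathcal D_j$,
$$\partial_gU=\sum_{l\in\Lambda_j}\int_0^\infty c(g,f_{l,s})\,\tilde T_s^\theta Z_l\,ds,\qquad Z_l=i\big(V_lU-\theta(U)V_l\big).\tag{14}$$
Each $V_l$ is a bounded operator on $\mathcal H$, since no monomial mixes reservoirs.

**Step 2. We show that $\tilde\omega_+(A^*Z_l)=0$ for all $A\in\mathcal O_0$.**

The vector $U$ is a limit in $\mathcal Y$ of unitaries $U_n\in\mathcal E$. Hence $U_n\Omega$ converges weakly to some $\Psi\in\mathcal H$. Put $A_t=\tilde T_t^\theta A$, an operator of norm $\|A\|$. Then
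$$\omega(A_t^*\,\partial_{g_t}U)=\big\langle a^*(\rho^{1/2}\bar g_t)A_t\Omega,\ \Psi\big\rangle_{\mathcal H}.$$

The vectors $a^*(\rho^{1/2}\bar g_t)A_t\Omega$ are bounded for $t\ge0$. For a Fermi reservoir this is clear. For a Bose reservoir it suffices to bound $a(\rho^{1/2}\bar g_t)A_t\Omega=(\partial_{g_t}A_t)\Omega$. Formula (9) does this, because $\partial_gA$ and the $V_l$ are bounded operators and $s\mapsto c(g,f_{l,s})$ is integrable.

These vectors tend weakly to zero, because $a(\rho^{1/2}\bar g_t)\to0$ strongly on finite-particle vectors. So $\omega(A_t^*\,\partial_{g_t}U)\to0$ as $t\to\infty$.

On the other hand, (14) gives
$$\omega(A_t^*\,\partial_{g_t}U)=\sum_l\int_{-t}^\infty c(g,f_{l,s})\;\omega\big(\tilde\tau^t(A^*\,\tilde T_s^\theta Z_l)\big)\,ds .$$
The last factor is bounded by $2\|A\|\|V_l\|$, and it converges to $\tilde\omega_+(A^*\tilde T_s^\theta Z_l)$. Dominated convergence and Lemma 6(i) prove the claim.

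**Step 3. Differentiation at $\eta=0$.** Let $E=i\,\partial_\eta w_\eta|_{\eta=0}$ and $E_j=E-\beta_jV$. Then $i\,\partial_\eta U|_{\eta=0}=E_j$, and $Z_l=0$ at $\eta=0$. Put
$$Z'_l=i\big(V_lE_j-\theta_j(E_j)V_l\big).$$
By (Q3), $\tilde\omega_+$ is continuous in $\eta$. Divide (14) and the conclusion of Step 2 by $\eta$, and let $\eta\to0$. This gives
$$\partial_gE_j=\sum_{l\in\Lambda_j}\int_0^\infty c(g,f_{l,s})\,(T^0)_s^{\theta_j}Z'_l\,ds\quad(g\in\mathcal D_j),\qquad Z'_l\in\mathcal Z(\omega_+).$$
The first relation holds for every $j$, so $E$ is causal. Hence $Z'_l$ is causal, and Proposition 7(ii) gives $Z'_l=0$.

It follows that $\partial_gE_j=0$ for all $g\in\mathcal D_j$. So $E_j$ contains no particle of reservoir $j$. As this holds for all $j$,
$$E=m+\sum_j\beta_jV^{(j)}\qquad\text{for some }m\in M_d .$$
The relations $Z'_l=0$ now say that every coefficient of $V^{(j)}$ commutes with
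$$E_j=m-\beta_jH_S+\sum_i(\beta_i-\beta_j)V^{(i)}.\tag{15}$$

**Step 4. The contradiction.** Differentiate (13) in $\eta$ and then in $t$, both at $0$. The terms containing derivatives of the form factors cancel, leaving $[V,E]=0$. Summing the relations $[V^{(j)},E-\beta_jV]=0$ over $j$ then gives $[H_S,E]=[m,V]$. The constant terms of this identity give $[H_S,m]=0$.

By (15), $m-\beta_jH_S$ commutes with $V^{(j)}$, and we have just seen that it commutes with $H_S$. So it is a scalar for $j=1,2$. Since $\beta_1\ne\beta_2$, $H_S$ is a scalar.

By (15) again, the coefficients of $V^{(2)}$ commute with $V^{(1)}$, so they are scalars too. Then every matrix commutes with $H_S$ and $V^{(2)}$, contradicting $d\ge2$. ∎

## 9. The golden rule does not suffice at strong coupling

Take one Fermi reservoir, with
$$f(u)=(u^2-1)e^{-u^2/2},\qquad V=\tfrac14\sigma_z+\lambda\sigma_x\varphi(f).$$
Conditions (A) and (I) hold for $\lambda\ne0$. The golden rule condition also holds, since $f$ does not vanish at the Bohr frequencies $0$ and $\pm\frac12$. Condition (N) fails only at $u=\pm1$.

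Put $g=-2i\lambda(u+1)e^{-u^2/2}$ and $X=-\frac i2\sigma_x+\sigma_y+\sigma_z\varphi(g)$. We have $\{\varphi(f),\varphi(g)\}=i\lambda\sqrt\pi$ and $iug-2\lambda f=ig$. Therefore
$$\tfrac{d}{dt}\tau^t(X)\big|_{t=0}=\tfrac12\sigma_x+i\big(\tfrac14+\sqrt\pi\lambda^2\big)\sigma_y+i\sigma_z\varphi(g).$$
For $\lambda^2=3/(4\sqrt\pi)$ the right side equals $iX$. Then $\tau^t(X)=e^{it}X$, and relaxation fails. So (N) cannot be replaced by the golden rule condition in Theorem 1, and non-zero exceptional couplings do occur in Theorem 2.
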